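\documentclass[12pt]{amsart}

\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]

\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\He}{\ensuremath{\mathbb{H}}}
\newcommand{\g}[1]{\ensuremath{\mathfrak{#1}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\e}{\varepsilon}

\DeclareMathOperator{\diver}{div}

\begin{document}
\title[Nonplanar area-minimizing intrinsic graphs]{Nonplanar area-minimizing
intrinsic graphs\\ in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Heisenberg group $\He^n$, $n\geq 2$, contains a smooth entire
area-minimizing intrinsic graph that is not a vertical hyperplane.
This settles the Bernstein problem in the remaining cases $n=2,3,4$.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface is area-minimizing if no compactly supported
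modification decreases its area. Entire minimal graphs in $\R^m$ have
this property, and the Bernstein problem asks whether they must be
hyperplanes. The answer is yes for $m\leq 8$~\cite{S68} and no for
$m\geq 9$~\cite{BDG69}. The same question is a basic one in the
sub-Riemannian Heisenberg group $\He^n$. There, one considers
intrinsic graphs, which are graphs in the direction of a horizontal
left-invariant vector field, and the flat models are the vertical
hyperplanes. An account of the subject can be found in~\cite{SC16}.

Barone Adesi, Serra Cassano and Vittone~\cite{BSV07} asked whether an
entire area-minimizing intrinsic graph in $\He^n$ must be a vertical
hyperplane. They proved this for graphs of class $C^2$ when $n=1$, and
obtained counterexamples for $n\geq 5$ as vertical cylinders over the
graphs of~\cite{BDG69}. The cases $n=2,3,4$, in which no cylinder is a
counterexample, were left open. Rigidity in $\He^1$ has since been
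extended to complete stable surfaces without characteristic
points~\cite{DGNP10,HRR10} and to $C^1$ and Lipschitz
graphs~\cite{GR15,NS19}, while it fails for less regular
graphs~\cite{MSV08}. The strongest result that we know in the open
cases also points towards rigidity: Giovannardi, Pinamonti and
Verzellesi~\cite{GPV24} characterized vertical hyperplanes in $\He^2$
under additional structural assumptions. We are not aware of an
earlier solution for any of the three values of $n$.

Here we show that the answer is negative as soon as $n\geq 2$. Our
setup resembles the method by which D\'{\i}az-Ramos and
Dom\'{\i}nguez-V\'{a}zquez~\cite{DD12}, building on work of Berndt and
Br\"{u}ck~\cite{BB01}, found inhomogeneous isoparametric hypersurfaces
in complex hyperbolic spaces. They attach to a real subspace $\g{w}$
of the root space $\g{g}_\alpha$ the group with Lie algebra
$\g{a}\oplus\g{w}\oplus\g{g}_{2\alpha}$, and control the mean
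curvature of hypersurfaces that are unions of its orbits. This
group also acts on the boundary at infinity, which is a Heisenberg group
together with a point. We take $\g{w}$ Lagrangian and ask for
invariance only under $\exp\g{w}$. The other two summands move the
hypersurface: $\g{g}_{2\alpha}$ produces a calibration, and $\g{a}$
provides a growth estimate and the rescaling that makes the graph
entire.

The outcome is stated in Theorem~\ref{thMain}. In $\He^1$ the same
symmetry leads to the Grushin plane~\cite{AB08} and to the nonsmooth
example of Monti, Serra Cassano and Vittone~\cite{MSV08}, which is the
closest relative of ours. We borrow the Riemannian approximation
of the minimal surface equation from~\cite{P04,CHY07}, and the idea of
obtaining a complete hypersurface by rescaling solutions of boundary
value problems from~\cite{HS85}. The new analytic ingredient is the
pair of inequalities~\eqref{eqMonotone}. They keep the graph from
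degenerating, so that a regularity theorem of Capogna, Citti and
Manfredini~\cite{CCM10} can be applied.

\section{Preliminaries}\label{secPreliminaries}

We write $\He^n$ as $\R^n\times\R^n\times\R$ with the product
\[
(x,y,t)(\bar x,\bar y,\bar t)
=(x+\bar x,\,y+\bar y,\,t+\bar t+\langle x,\bar y\rangle).
\]
The vector fields $X_i=\partial_{x_i}$,
$Y_i=\partial_{y_i}+x_i\partial_t$ and $T=\partial_t$ are
left-invariant, and have zero divergence with respect to Lebesgue
measure. The group $\He^n$ is the nilpotent factor of an Iwasawa
decomposition $KAN$ of $SU(1,n+1)$. In the notation of~\cite{DD12},
the horizontal space $\g{g}_\alpha$ has the orthonormal basis
$X_1,\dots,X_n,Y_1,\dots,Y_n$, with $JX_i=Y_i$, and
$\g{g}_{2\alpha}=\R T$. The group $A$ acts by the dilations
$(x,y,t)\mapsto(\lambda x,\lambda y,\lambda^2t)$.

A point of a hypersurface is characteristic if all horizontal vectors
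at that point are tangent. A vertical hyperplane is a set defined by a
nontrivial affine equation in $(x,y)$. Put $x=(x_1,x')$. The intrinsic
graph of a function $u(x',y,t)$, defined on an open subset of
$\{x_1=0\}\cong\R^{2n}$, consists of the points $z\exp(u(z)X_1)$. In
our coordinates this is the set $\{x_1=u(x',y,t)\}$. It is called
entire if $u$ is defined on all of $\R^{2n}$.

The perimeter $P(E;U)$ of a measurable set $E$ in an open set $U$ is
the supremum of $\int_E\diver V$ over the horizontal fields
$V\in C^1_c(U)$ with $|V|\leq 1$. We say that $\partial E$ is
area-minimizing if $P(E;U)\leq P(E';U)$ whenever $U$ is bounded and
$E'$ agrees with $E$ outside a compact subset of $U$. This is the case
if $\partial E$ is smooth and its outer horizontal unit normal $\nu_E$
extends to a smooth horizontal unit field $\nu$ on $\He^n$ with
$\diver\nu=0$; see~\cite{BSV07}. Indeed, if $P(E';U)$ is finite,
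integration by parts in $\int(\chi_E-\chi_{E'})\diver\nu=0$ gives
\[
P(E;U)=\int_U\langle\nu,\nu_E\rangle\,dP(E;\cdot)
=\int_U\langle\nu,\nu_{E'}\rangle\,dP(E';\cdot)\leq P(E';U).
\]
Such a field $\nu$ is called a calibration.

For $\e>0$, let $g_\e$ be the Riemannian metric for which the $X_i$,
the $Y_i$ and $\e T$ are orthonormal. The mean curvature of a
hypersurface is, up to sign, the divergence of any unit extension of
its normal. For an intrinsic graph, we choose the extension whose
components do not depend on $x_1$. Then the graph of $u$ is seen to be
$g_\e$-minimal exactly when
\begin{equation}\label{eqIntrinsic}
\sum_{i=1}^{2n}Z_i\biggl(\frac{Z_iu}{\sqrt{1+\sum_j(Z_ju)^2}}\biggr)=0,
\end{equation}
where $Z_1,\dots,Z_{2n}$ are the fields $X_2,\dots,X_n$,
$Y_2,\dots,Y_n$, $\partial_{y_1}+u\,\partial_t$ and $\e\partial_t$.
The main theorem of~\cite{CCM10} reads as follows. \emph{Let
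$n\geq 2$, and let $u_j$ be smooth solutions of~\eqref{eqIntrinsic} on
an open subset of $\R^{2n}$, with parameters $\e_j\to 0$. If the $u_j$
are bounded in the Euclidean $C^1$ norm and converge uniformly to $u$,
then $u$ is of class $C^\infty$.}

We also need two standard facts about quasilinear elliptic operators
$\M$ whose coefficients are smooth functions of the point and of the
gradient. The first is the comparison
principle~\cite[Theorem~10.1]{GT01}: if $U$ is a bounded domain,
$F,G\in C^2(U)\cap C(\bar U)$, $\M G\geq\M F$ in $U$ and $G\leq F$ on
$\partial U$, then $G\leq F$ in $U$. The second is that a $C^1$ bound
for solutions, together with uniform ellipticity, gives bounds for all
their derivatives. This holds in the interior, and up to the boundary
for smooth Dirichlet problems, by~\cite[Theorems~13.6 and~13.7]{GT01}
and Schauder theory.

\section{The examples}\label{secExamples}

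Fix $n\geq 2$, and let $\g{w}\subset\g{g}_\alpha$ be the span of
$Y_1,\dots,Y_n$. The subgroup $\exp\g{w}$ acts on the left by
translating $y$, so it preserves every hypersurface
$M=\{t=F(x)\}$. For $\e\geq 0$ we put
\[
\omega=|x|^2+\e^2,\qquad W=\sqrt{\omega+|\nabla F|^2},\qquad
\nu_\e=\frac{1}{W}\Bigl(\sum_{i=1}^n(F_iX_i-x_iY_i)-\e^2T\Bigr),
\]
where subscripts of $F$ denote partial derivatives. If $\e>0$, then
$\nu_\e$ is a unit field for $g_\e$ that is normal to $M$, whereas
$\nu_0$ extends the horizontal unit normal. We have
$\diver\nu_\e=\diver(\nabla F/W)=W^{-3}\M_\e F$, with
\begin{gather*}
\M_\e F=\omega\Delta F-\Theta+\Cu,\\
\Theta=\langle x,\nabla F\rangle,\qquad
\Cu=|\nabla F|^2\Delta F-\nabla^2F(\nabla F,\nabla F).
\end{gather*}
Our task is to find a smooth solution of $\M_0F=0$ on $\R^n$ with
$F_1\geq 1$.

The operator $\M_\e$ is elliptic, except at the origin when $\e=0$,
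and it is invariant under the orthogonal group of
$\g{w}^\perp\cong\R^n$. The dilations in $A$ act by
$F^\lambda(x)=\lambda^{-2}F(\lambda x)$, and $\M_\e F=0$ implies
$\M_{\e/\lambda}F^\lambda=0$.

We will work with functions of $x_1$ and $\rho=|x'|$. For these we
write $p=F_1$, $q=F_\rho$ and $m=(n-2)q^3/\rho$. The quotient $q/\rho$
extends continuously to $\rho=0$. We have $\Theta=x_1p+\rho q$,
$\Delta F=F_{11}+F_{\rho\rho}+(n-2)q/\rho$, and
\begin{equation}\label{eqCubic}
\begin{aligned}
\Cu&=p^2F_{\rho\rho}+q^2F_{11}-2pqF_{1\rho}+(n-2)(p^2+q^2)\frac{q}{\rho}\\
&=p^2\Delta F+(q^2-p^2)F_{11}-2pqF_{1\rho}+m.
\end{aligned}
\end{equation}

Let $F$ be a smooth solution of $\M_\e F=0$ of this form, with $\e>0$.
The linearization of $\M_\e$ at $F$ is the elliptic operator
\[
\Li\phi=W^2\Delta\phi-\nabla^2\phi(\nabla F,\nabla F)+\langle b,\nabla\phi\rangle,
\qquad b=2(\Delta F)\nabla F-2(\nabla^2F)\nabla F-x,
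\]
which has no term of order zero. Using the equation, its first
derivatives and its rotational invariance, respectively, we get
\begin{equation}\label{eqLinear}
\Li F=2\Cu,\qquad \Li F_j=F_j-2x_j\Delta F,\qquad \Li(x_2F_1-x_1F_2)=0.
\end{equation}
The product rule and~\eqref{eqCubic} then give
\begin{equation}\label{eqStretch}
\begin{aligned}
\Li(x_1p)&=2(p^2-x_1^2)\Delta F+2W^2F_{11}-4p(pF_{11}+qF_{1\rho})\\
&=2\bigl(\Cu-m+\omega F_{11}-x_1^2\Delta F\bigr).
\end{aligned}
\end{equation}
At an interior maximum of $|\nabla F|$ we have
$(\nabla^2F)\nabla F=0$, and hence $\Delta F=\Theta/W^2$.
By~\eqref{eqLinear}, at such a point
\[
0\geq\tfrac12\Li|\nabla F|^2\geq|\nabla F|^2-2\Theta\Delta F
\geq|\nabla F|^2\bigl(1-2|x|^2/W^2\bigr).
\]
It follows that
\begin{equation}\label{eqGradient}
|\nabla F|\leq|x|\quad\text{at every interior maximum of $|\nabla F|$}.
\end{equation}
\medskip

We begin the construction with a Dirichlet problem. Consider the
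ellipsoid $\Omega=\{2x_1^2+\rho^2<1\}$ and its half
$\Omega^+=\Omega\cap\{x_1>0\}$. For $\e>0$ and $0<s\leq 2$ we want to
solve
\begin{equation}\label{eqDirichlet}
\M_\e F=0\ \text{ in $\Omega$},\qquad F=sx_1\ \text{ on $\partial\Omega$}.
\end{equation}
A solution is unique by the comparison principle. Hence it depends
only on $(x_1,\rho)$ and is odd in $x_1$.

Since $\M_\e(sx_1)=-sx_1$, the function $sx_1$ is a supersolution in
$\Omega^+$. We claim that
\[
\Phi=x_1h,\qquad h=\sqrt{s^2-B+B(2x_1^2+\rho^2)},\qquad B=\min\{s^2,1\},
\]
is a subsolution there. Put $\xi=2Bx_1^2/h^2$ and $\eta=B\rho^2/h^2$,
so that $\xi+\eta\leq 1$. Then $\Phi_1=h(1+\xi)$,
$\Phi_\rho=Bx_1\rho/h$, and
\[
\Phi_{11}=\frac{2Bx_1}{h}(3-\xi),\qquad
\Phi_{1\rho}=\frac{B\rho}{h}(1-\xi),\qquad
\Phi_{\rho\rho}=\frac{Bx_1}{h}(1-\eta).
\]
In particular $\omega\Delta\Phi\geq|x|^2\Phi_{11}$, and the last term
in the first line of~\eqref{eqCubic} is nonnegative. Therefore
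\begin{align*}
\frac{\M_\e\Phi}{x_1h}
&\geq(\xi+2\eta)(3-\xi)-(1+\xi+\eta)+B\bigl((1+\xi)^2-\eta(3-\xi)\bigr)\\
&=B(1+\xi)^2-(1-\xi)^2+\eta\bigl((2-B)(3-\xi)-1\bigr)\\
&\geq B(1+\xi)^2-(1-\xi)^2+\eta.
\end{align*}
This is nonnegative if $B=1$, and also if $B=s^2$, because then
$\eta=1-\xi$. The claim follows.

Both barriers agree with $F$ on $\partial\Omega^+$. Thus any smooth
solution of~\eqref{eqDirichlet} satisfies
\begin{equation}\label{eqBarriers}
\Phi\leq F\leq sx_1\quad\text{in $\Omega^+$}.
\end{equation}
Comparing normal derivatives and using $B\leq s^2$, we find a function
$\mu$ such that
\begin{equation}\label{eqBoundary}
p=s+2\mu x_1,\quad q=\mu\rho,\quad 0\leq\mu\leq sx_1
\qquad\text{on $\partial\Omega\cap\{x_1\geq 0\}$}.
\end{equation}
Hence $|\nabla F|\leq 2s$ on $\partial\Omega$, and~\eqref{eqGradient}
yields
\begin{equation}\label{eqFour}
|\nabla F|\leq 4\quad\text{in $\Omega$}.
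\end{equation}

The Dirichlet problem for $\Li$ is uniquely solvable. So the implicit
function theorem and~\eqref{eqFour} allow us to continue the solution
$F=0$ from $s=0$ to $s=2$. Consequently, \eqref{eqDirichlet} has a
solution $F\in C^\infty(\bar\Omega)$, which depends continuously on
$(s,\e)$ in $C^2(\bar\Omega)$. Since
$\e^{-2}\M_\e=\Delta+\e^{-2}\M_0$, the implicit function theorem and
uniqueness also show that $F\to sx_1$ in $C^2(\bar\Omega)$ as
$\e\to\infty$.

The function $g=F/x_1=\int_0^1F_1(\tau x_1,x')\,d\tau$ is smooth and
positive on $\bar\Omega$. Positivity follows from~\eqref{eqBarriers}
away from the origin, and from Hopf's boundary lemma in $\Omega^+$ at
the origin. Next, $x_2F_1-x_1F_2$ is nonnegative on the boundary of
$\Omega^+\cap\{x_2>0\}$: it vanishes if $x_2=0$, it equals $x_2g$ if
$x_1=0$, and on $\partial\Omega$ we can use~\eqref{eqBoundary}.
By~\eqref{eqLinear} and the maximum principle it is nonnegative
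inside, that is,
\begin{equation}\label{eqRotation}
x_1q\leq\rho p\quad\text{in $\Omega^+$}.
\end{equation}
\medskip

The central step is to prove that \emph{every solution
of~\eqref{eqDirichlet} satisfies}
\begin{equation}\label{eqMonotone}
q\geq 0\quad\text{and}\quad x_1p\geq F\qquad\text{in $\Omega^+$}.
\end{equation}
We fix $s$ and vary $\e$. Inequalities~\eqref{eqMonotone} imply
$\Theta/x_1\geq p\geq g>0$, and hence
\begin{equation}\label{eqOpen}
p>0,\qquad\frac{\Theta}{x_1}>0,\qquad
\frac{p}{g}>1-\frac{\e^2}{16+\e^2}\qquad\text{on $\bar\Omega$}.
\end{equation}
Here $\Theta/x_1$ is extended across $x_1=0$ in the same way as $g$.
Condition~\eqref{eqMonotone} is closed in $\e\in(0,\infty)$.
Condition~\eqref{eqOpen} is open, and it holds for large $\e$ because
$F\to sx_1$. By connectedness, it is enough to show
that~\eqref{eqOpen} implies~\eqref{eqMonotone}. So let us
assume~\eqref{eqOpen}.

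Suppose that the minimum of $q/p$ on the closure of $\Omega^+$ is
$-\delta<0$. Since $q=0$ if $x_1\rho=0$, and $q\geq 0$ at the points
in~\eqref{eqBoundary}, the minimum is attained at some
$(x_1,\rho,0,\dots,0)\in\Omega^+$ with $\rho>0$. As $F_2=qx_2/\rho$,
the function $\phi=F_2+\delta F_1$ has a local minimum, equal to zero,
at this point. There, the vector $(\delta,1)$ is orthogonal to $(p,q)$
and lies in the kernel of the Hessian of $F$ in the variables
$(x_1,\rho)$. Thus the first three terms in the first line
of~\eqref{eqCubic} add up to zero, and
$\Cu=(n-2)|\nabla F|^2q/\rho\leq 0$. The equation gives
$\omega\Delta F=\Theta-\Cu>0$. But then, by~\eqref{eqLinear},
\[
\Li\phi=-2(\rho+\delta x_1)\Delta F<0,
\]
which is impossible at a local minimum. Hence $q\geq 0$, and so
$m\geq 0$ and $\Theta\geq x_1p$ in~$\Omega^+$.

Suppose now that the minimum of $p/g$ is $1-\delta<1$. From
\eqref{eqOpen}, \eqref{eqFour} and $\omega\leq 1+\e^2$ we get
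\begin{equation}\label{eqDelta}
\delta<1,\qquad\delta\omega<\e^2,\qquad\delta p^2<\e^2.
\end{equation}
We have $p/g=1$ if $x_1=0$, and $p/g\geq 1$ on $\partial\Omega$
by~\eqref{eqBoundary}. Therefore $\phi=x_1p-(1-\delta)F$ has a local
minimum at a point of $\Omega^+$. At this point
\[
F_{11}=-\frac{\delta p}{x_1},\qquad F_{1\rho}=\frac{(1-\delta)q}{x_1}.
\]
Using \eqref{eqLinear}, \eqref{eqStretch} and
$\Cu=\Theta-\omega\Delta F$, we obtain
\[
\tfrac12\Li\phi=\delta\Theta+\omega F_{11}-m-(x_1^2+\delta\omega)\Delta F.
\]
The first two terms are estimated by~\eqref{eqRotation}, and the last
one by the second line of~\eqref{eqCubic}:
\begin{align*}
\delta\Theta+\omega F_{11}
&=\frac{\delta}{x_1}\bigl(x_1^2p+x_1\rho q-\omega p\bigr)
\leq-\frac{\delta\e^2p}{x_1},\\
(\omega+p^2)\Delta F
&=\Theta-m+(p^2-q^2)F_{11}+2pqF_{1\rho}
\geq x_1p-m-\frac{\delta p^3}{x_1}.
\end{align*}
Put $\vartheta=(x_1^2+\delta\omega)/(\omega+p^2)$. Then
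$\vartheta\leq 1$ by~\eqref{eqDelta}, so the terms containing $m$ can
be discarded, and
\[
\tfrac12\Li\phi\leq\frac{p}{x_1}
\bigl(-\delta\e^2+\vartheta(\delta p^2-x_1^2)\bigr).
\]
The right-hand side is negative if $x_1^2\geq\delta p^2$. Otherwise
$\vartheta\leq\delta$, and the expression in parentheses is at most
$\delta(\delta p^2-\e^2)<0$. In both cases we contradict
$\Li\phi\geq 0$. This completes the proof of~\eqref{eqMonotone}.

Inequalities~\eqref{eqMonotone} say that $g$ is nondecreasing in
$\rho$ and in $|x_1|$. In particular,
\begin{equation}\label{eqLower}
F_1\geq g\geq F_1(0)\quad\text{in $\Omega$}.
\end{equation}
\medskip

We now let $\e$ tend to zero while keeping the slope at the origin
fixed. Let $0<a<1/2$. By~\eqref{eqBarriers} we have
$\sqrt{s^2-B}\leq F_1(0)\leq s$. Hence, for each $\e$, there is
$s\in[a,2]$ such that $F_1(0)=a$. Along a sequence $\e\to 0$ these
values of $s$ converge and, by~\eqref{eqFour}, the solutions converge
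uniformly on $\bar\Omega$ and smoothly on compact subsets of
$\Omega\setminus\{0\}$. The limit $F$ solves $\M_0F=0$ in
$\Omega\setminus\{0\}$ and satisfies \eqref{eqBarriers},
\eqref{eqRotation} and~\eqref{eqMonotone}.

For $0<\lambda<1$, the function $F^\lambda$ solves the same equation
in $\Omega^+$. On $\partial\Omega^+$ we have
$F^\lambda\geq\Phi^\lambda\geq\Phi=F$, so $F^\lambda\geq F$ in
$\Omega^+$ by comparison. Differentiating at $\lambda=1$ gives
$x_1p+\rho q\leq 2F$. Together with~\eqref{eqMonotone}, this implies
$x_1p\leq 2F$ and $\rho q\leq x_1p$. Multiplying the last inequality
by~\eqref{eqRotation}, we conclude that
\begin{equation}\label{eqHarnack}
0\leq q\leq p,\qquad |\nabla F|\leq\frac{3F}{x_1}\qquad\text{in $\Omega^+$}.
\end{equation}

Let $G_a(x)=a^{-2}F(ax)$, which is defined on $a^{-1}\Omega$ and alsosatisfies \eqref{eqMonotone} and~\eqref{eqHarnack}. We rescale the
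approximating solutions in the same way and call them the
\emph{approximants} of $G_a$. Each approximant $G$ is a smooth
solution of $\M_{\e/a}G=0$ with $G_1(0)=1$ and, by~\eqref{eqLower},
$G_1\geq 1$.\medskip

To let $a$ tend to zero we need an upper bound for $G_a$. Consider the
polynomial
\[
Q=2x_1+8(n+2)x_1^2+x_1\rho^2-\rho^4.
\]
Near the origin, and for $x_1\geq 0$, we have
\begin{gather*}
Q_1=2+O(|x|),\qquad Q_\rho=\rho(2x_1-4\rho^2),\qquad Q_{1\rho}=2\rho,\\
Q_{11}=16(n+2),\qquad \Delta Q-Q_{11}=2(n-1)x_1-4(n+1)\rho^2.
\end{gather*}
Thus $\Delta Q>0$, and the second line of~\eqref{eqCubic} gives, for
every $\e\geq 0$,
\begin{align*}
\M_\e Q&\geq 16(n+2)\rho^2-2x_1+4\bigl(2(n-1)x_1-4(n+1)\rho^2\bigr)
-C|x|(x_1+\rho^2)\\
&\geq(6-C|x|)(x_1+\rho^2),
\end{align*}
where $C$ depends only on $n$. Hence $Q$ is a subsolution in a half
ball $U=\{|x|<r,\,x_1>0\}$, whose radius $r<1$ depends only on $n$.

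The compact set $K=\{|x|=r,\,x_1\geq 0,\,Q\geq 0\}$ is contained in
$\{x_1>0\}$. On $\partial U\setminus K$ we have $Q\leq 0$. If an
approximant satisfied $G\geq Q$ on $K$, then $G\geq Q$ on
$\partial U$, and hence in $U$. This would give
$G_1(0)\geq Q_1(0)=2$, a contradiction. Passing to the limit, we get
\[
\min_KG_a\leq\max_KQ\qquad\text{for every $a$}.
\]
By~\eqref{eqHarnack} we have $|\nabla\log G_a|\leq 3/x_1$ for $x_1>0$.
So $G_a$ remains bounded on each compact subset of $\{x_1>0\}$ as
$a\to 0$. Since $G_a/x_1$ is nondecreasing in $|x_1|$, this quotient
remains bounded on each bounded subset of $\{x_1\neq 0\}$. Using
\eqref{eqHarnack} again, we see that the $G_a$ are uniformly Lipschitz
on each ball of $\R^n$ as $a\to 0$.

Along a sequence $a_j\to 0$, the functions $G_{a_j}$ therefore
converge locally uniformly on $\R^n$, and smoothly away from the
origin. From now on, $F$ denotes their limit. It is locally Lipschitz
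and odd in $x_1$. On $\R^n\setminus\{0\}$ it is smooth and satisfies
$\M_0F=0$, $p\geq 1$ and $|q|\leq p$. In particular,
$x_1\mapsto F(x_1,x')$ is an increasing bijection of $\R$ for each
$x'$. We define $u$ on the whole of $\R^{2n}$ by
\[
F(u(x',y,t),x')=t.
\]

It remains to check that $F$ is smooth at the origin. For each $j$,
choose an approximant $G^{(j)}$ of $G_{a_j}$ whose parameter $\e/a_j$
is less than $1/j$, and which is within $1/j$ of $G_{a_j}$, both
uniformly on the unit ball and in the $C^1$ norm along the unit
sphere. By~\eqref{eqGradient}, the gradients of the $G^{(j)}$ are
uniformly bounded on the unit ball. As $G^{(j)}$ is odd in $x_1$ and
$G^{(j)}_1\geq 1$, the equation $G^{(j)}(u_j,x')=t$ defines a smooth
function $u_j$ on $\{|x'|<1/2,\,|t|<1/2\}\subset\R^{2n}$. It does not
depend on $y$, and
\[
|u_j|\leq|t|,\qquad 0<\partial_tu_j\leq 1,\qquad
|\nabla_{x'}u_j|\leq\max_{|x|\leq 1}|\nabla G^{(j)}|.
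\]
Moreover, $|u_j-u|\leq\max_{|x|\leq 1}|G^{(j)}-F|\to 0$. The intrinsic
graph of $u_j$ is an open part of $\{t=G^{(j)}(x)\}$, which is minimal
for the corresponding Riemannian metric. So the $u_j$
solve~\eqref{eqIntrinsic} with parameters tending to zero, and the
theorem of~\cite{CCM10} shows that $u$ is smooth near the origin.
Since $F$ is locally Lipschitz, $\partial_tu>0$ there. The implicit
function theorem now shows that $F$ is smooth on all of $\R^n$.

By continuity, $F_1\geq 1$ and $\M_0F=0$ everywhere. Then $W\geq 1$,
and $\nu_0$ is a smooth horizontal unit field on $\He^n$ with zero
divergence. It is a calibration for the set
$\{t>F(x)\}=\{x_1<u\}$. Finally, the boundary of this set meets each
vertical line exactly once, so it is not a vertical hyperplane.
Together with the result of~\cite{BSV07} for $n=1$, we have proved

\begin{theorem}\label{thMain}
For every $n\geq 2$ there is a function $F\in C^\infty(\R^n)$ with
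$F_1\geq 1$ such that $M=\{(x,y,t)\in\He^n:t=F(x)\}$ is
area-minimizing. The hypersurface $M$ is the intrinsic graph of a
function $u\in C^\infty(\R^{2n})$, has no characteristic points, and
is not a vertical hyperplane.

Consequently, vertical hyperplanes are the only entire area-minimizing
intrinsic graphs of class $C^2$ in $\He^n$ if and only if $n=1$.
\end{theorem}

The hypersurface $M$ is properly embedded, diffeomorphic to $\R^{2n}$
and stable. Thus \emph{the classification of complete stable surfaces
without characteristic points in~\cite{DGNP10,HRR10} does not extend
to any $\He^n$ with $n\geq 2$}. In particular, the additional
assumptions in~\cite{GPV24} cannot all be removed. The function $u$ is
even globally Lipschitz in our coordinates, since
$\partial_tu=1/p\leq 1$ and $|\nabla_{x'}u|=|q|/p\leq 1$.

The examples carry over to every group $N$ of Heisenberg type whose
horizontal space has dimension $2n\geq 4$. Dividing $N$ by a
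hyperplane of its center gives a homomorphism $\pi\colon N\to\He^n$
that is isometric on horizontal spaces. The horizontal lift of $\nu_0$
is a calibration for $\pi^{-1}(M)$, and each integral line of the lift
of $X_1$ meets $\pi^{-1}(M)$ once and transversally. So $\pi^{-1}(M)$
is again a smooth entire area-minimizing intrinsic graph, and it is
not invariant under the center of $N$.

The case $n=1$ shows where the dimension enters. The equation
$\M_0F=0$ then says that $F'/\sqrt{x^2+F'^2}$ is locally constant for
$x\neq 0$, so an odd increasing solution has the form $F=c\,x|x|$. Its
slope vanishes at the origin, and the corresponding function $u$ is a
multiple of $\operatorname{sgn}(t)\sqrt{|t|}$, as in~\cite{MSV08}. For
$n\geq 2$, the term $p^2F_{\rho\rho}$ in~\eqref{eqCubic} can balance
$\Theta$ near the origin, and this is what allows the slope to stay
positive.

\end{document}
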